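\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ped}{Ped}
\DeclareMathOperator{\Tr}{Tr}

\title{Type semigroups, comparison and real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise real rank zero, in terms of projections, traces and $K$-theory, for all separable exact $C^*$-algebras that are $\Zz$-stable or have finite nuclear dimension. Nothing is assumed about the ideal structure. The tracial half of the criterion holds whenever the algebra admits a type semigroup. We deduce that every free action of $\ZZ$ on the Cantor set has a crossed product of real rank zero, and we determine when this happens for $\ZZ^2$. Finally, we answer a question of Li and Willett: the uniform Roe algebra of $\ZZ$ has real rank zero, as does that of every bounded geometry space of asymptotic dimension one.
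\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We study real rank zero for $C^*$-algebras that are not simple. The paper has two aims. The first is a necessary and sufficient condition for real rank zero that is valid, under a mild comparison hypothesis, whatever the ideal structure. The second is to apply it to groupoids, and so to settle the problem, left open by Li and Willett \cite{LW}, of whether the uniform Roe algebra of $\ZZ$ has real rank zero.

Two earlier theorems serve as models. R{\o}rdam proved that a simple, unital, exact, finite, $\Zz$-stable $C^*$-algebra has real rank zero exactly when its $K_0$-group has dense image in the continuous affine functions on its trace simplex \cite{Ror04}. Pasnicu and R{\o}rdam proved that a separable purely infinite $C^*$-algebra has real rank zero exactly when its ideals are generated by projections and it is $K_0$-liftable \cite{PR}. Here $A$ is \emph{$K_0$-liftable} if $K_0(A)\to K_0(A/I)$ is surjective, or equivalently $K_1(I)\to K_1(A)$ is injective, for every ideal $I$. In stable rank one there is also a criterion in terms of the Cuntz semigroup \cite{CEI}. None of these results applies to a typical non-minimal dynamical system, whose algebra may have finite, infinite and elementary subquotients at once.

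Our method comes from the work of Pask, Sierakowski and Sims \cite{PSS}, who build on that of Rainone \cite{Rai}. To decide whether a crossed product is stably finite or purely infinite, they pass to a type semigroup with Riesz refinement, obtain either an inequality or a state from Tarski's theorem, and realise states by unbounded traces. Real rank zero of the coefficient algebra is one of their hypotheses. We use these three tools in every ideal generated by a projection, and obtain real rank zero as the conclusion.

We assume that the Cuntz semigroup has $m$-comparison for some $m$ (Definition~\ref{def.comp}). This holds if $A$ has finite nuclear dimension \cite{Rob} or is $\Zz$-stable \cite{Ror04}.

\begin{main}\label{thmA}
Let $A$ be a separable exact $C^*$-algebra with $m$-comparison for some $m$. Then the following are equivalent:
\begin{enumerate}
\item $A$ has real rank zero;
\item $A$ is $K_0$-liftable and admits a type semigroup (Definition~\ref{def.type}); and
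\item $A$ is $K_0$-liftable and has enough projections (Definition~\ref{def.enough}).
\end{enumerate}
\end{main}

For $\Zz$-stable algebras the last condition simplifies. It shows that the obstructions found in \cite{Ror04} and \cite{PR} are together the only ones.

\begin{main}\label{thmB}
A separable exact $\Zz$-stable $C^*$-algebra $A$ has real rank zero if and only if
\begin{enumerate}
\item every ideal of $A\otimes\Kk$ is generated by projections;
\item $A$ is $K_0$-liftable; and
\item for every unital corner $C$ of $A\otimes\Kk$, the image of $K_0(C)$ is uniformly dense in the continuous real affine functions on the tracial state space of $C$.
\end{enumerate}
\end{main}

Amenable principal ample groupoids always supply a type semigroup, so for them only the $K$-theoretic condition remains. Dynamic asymptotic dimension was introduced in \cite{GWY}.

\begin{main}\label{thmC}
Let $G$ be a second-countable, principal, ample Hausdorff groupoid of finite dynamic asymptotic dimension. Then $C^*_r(G)$ has real rank zero if and only if $K_0(C^*_r(G))\to K_0(C^*_r(G|_Y))$ is surjective for every closed invariant $Y\subseteq G^{(0)}$. This is always the case when the dynamic asymptotic dimension is at most one.
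\end{main}

Real rank zero is known for free minimal actions of $\ZZ^d$ on the Cantor set \cite{Put,Phi}. Bezuglyi, Niu and Sun obtained it for aperiodic homeomorphisms with finitely many minimal sets \cite{BNS}. For $d\le2$ we can treat all free actions.

\begin{main}\label{thmD}
Let $\Omega$ be a zero-dimensional compact metrisable space.
\begin{enumerate}
\item For every free action of $\ZZ$, the algebra $C(\Omega)\rtimes\ZZ$ has real rank zero.
\item For a free action of $\ZZ^2$, the algebra $C(\Omega)\rtimes\ZZ^2$ has real rank zero if and only if any two disjoint closed invariant sets are separated by a clopen invariant set.
\end{enumerate}
\end{main}

Li and Willett \cite{LW} showed that a uniform Roe algebra $C^*_u(X)$ has stable rank one precisely when $X$ has asymptotic dimension zero, and that it then has real rank zero. They also showed that $C^*_u(\ZZ^2)$ does not have real rank zero. They left open whether real rank zero can occur in positive asymptotic dimension, even for $X=\ZZ$.

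\begin{main}\label{thmE}
If $X$ is a metric space of bounded geometry and asymptotic dimension at most one, then $C^*_u(X)$ has real rank zero. In particular $\ell^\infty(\Gamma)\rtimes_r\Gamma$ has real rank zero for $\Gamma=\ZZ$, and for every finitely generated virtually free group $\Gamma$.
\end{main}

Sections~\ref{sec.type} and~\ref{sec.comp} produce small projections and a means of comparing them with positive elements. The main step is the lifting result Proposition~\ref{prop.lift}. The last two sections contain the applications.

\section{Type semigroups and traces}\label{sec.type}

We first fix notation. Until Section~\ref{sec.roe}, all $C^*$-algebras are separable. Ideals are closed and two-sided unless called algebraic. We write $\Irr(D)$ for the spectrum of $D$, and call an ideal \emph{compact} if its spectrum is compact. For $y\in D$ the function $\pi\mapsto\|\pi(y)\|$ is lower semicontinuous on $\Irr(D)$, and $\{\pi:\|\pi(y)\|\ge\eps\}$ is compact for $\eps>0$. If $y\ge0$, then $\pi\mapsto\Tr\pi(y)$ is also lower semicontinuous \cite[Chapter~3]{Dix}. We write $V(A)$ for the Murray--von Neumann semigroup, $\precsim$ for Cuntz subequivalence, and $nc$ for the direct sum of $n$ copies of a projection $c$.

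Let $J$ be the ideal of $A\otimes\Kk$ generated by a nonzero projection $p$. It is compact. Its Pedersen ideal $\Ped(J)$ is the algebraic ideal generated by $p$, and contains $\overline{bJb}$ for each positive $b\in\Ped(J)$ \cite[Section~5.6]{Ped}. Let $T(J)$ be the cone of lower-semicontinuous tracial weights on $J$ that are finite at $p$, with the topology of pointwise convergence on $\Ped(J)$. Restriction identifies its base $\{\tau:\tau(p)=1\}$ with the tracial state space of $pJp$, which may be empty. Traces are extended to matrices without normalisation, and $d_\tau(b)=\lim_n\tau(b^{1/n})$.

Let $\Aff(J)$ be the space of continuous linear real functions on $T(J)$. We write $f<g$ if $f(\tau)<g(\tau)$ for all $\tau\ne0$. Self-adjoint elements $y\in\Ped(J)$ and classes $x\in K_0(J)\cong K_0(pJp)$ define functions $\hat y,\hat x\in\Aff(J)$. If $\pi$ is an irreducible representation of $J$ by compact operators, then $\hat x(\Tr\circ\pi)$ is an integer, and the next definition allows for this.

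\begin{defn}\label{def.enough}
A \emph{tolerance} for $J$ is a function $g\in\Aff(J)$ such that $g>0$, and $g(\Tr\circ\pi)>1$ for every irreducible representation $\pi$ of $J$ by compact operators. We say that $A$ \emph{has enough projections} if
\begin{itemize}
\item[(E1)] every ideal of $A\otimes\Kk$ is generated by projections,
\end{itemize}
and if, for every ideal $J$ generated by one nonzero projection and every tolerance $g$ for $J$,
\begin{itemize}
\item[(E2)] there is a full projection $c\in J$ with $\hat c<g$; and
\item[(E3)] for each $f\in\Aff(J)$ there is $x\in K_0(J)$ with $|f-\hat x|<g$.
\end{itemize}
\end{defn}

Under (E1), every compact ideal of $A\otimes\Kk$ is generated by one projection, and $\Irr(A)$ has a basis of compact open sets. The latter property passes to hereditary subalgebras and quotients.

Let $S$ be an abelian monoid with its algebraic preorder. It has \emph{Riesz refinement} if $a_1+a_2=b_1+b_2$ implies that $a_i=z_{i1}+z_{i2}$ and $b_j=z_{1j}+z_{2j}$ for some $z_{ij}\in S$. For $u\in S$ put $S_u=\{s:s\le nu\text{ for some }n\}$. A \emph{state} on $S_u$ is an additive map $S_u\to[0,\infty)$ sending $u$ to $1$. An \emph{order unit} of $S_u$ is an element $c$ with $S_c=S_u$.

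Given a homomorphism $S\to V(A)$, let $p_s\in A\otimes\Kk$ represent the image of $s$, let $J_s$ be the ideal it generates, and put $\hat s=\hat p_s$. The following axioms are modelled on the properties of crossed products exploited in \cite[Section~2]{PSS}.

\begin{defn}\label{def.type}
A \emph{type semigroup} for $A$ is an abelian monoid $S$ with Riesz refinement, together with a homomorphism $S\to V(A)$, such that:
\begin{itemize}
\item[(T1)] if $I$ is an ideal of $A\otimes\Kk$ and $b\notin I$ is positive, then $p_s\precsim b$ and $p_s\notin I$ for some $s\in S$;
\item[(T2)] if $p_s\in J_u$, then $s\in S_u$; and
\item[(T3)] if $p_u\ne0$, then every state on $S_u$ has the form $s\mapsto\tau(p_s)$ for exactly one $\tau\in T(J_u)$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem.rr0}
If $A$ is exact and has real rank zero, then $A$ is $K_0$-liftable and $V(A)$ is a type semigroup for $A$.
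\end{lemma}

\begin{proof}
By \cite{BP}, hereditary subalgebras of $A\otimes\Kk$ have approximate units of projections, and projections lift from its quotients. This gives (T1) and $K_0$-liftability. Riesz refinement is proved in \cite{AP}, and (T2) holds in every $C^*$-algebra. In (T3), a state on $S_u$ extends to a state on $K_0(p_uJ_up_u)$, which comes from a trace by \cite{BR,Haa}; see also \cite[Theorem~A]{PSS}. The trace is unique because projections span a dense subspace of $p_uJ_up_u$.
\end{proof}

The next lemma is due to Wehrung \cite{Weh}. We include the short proof.

\begin{lemma}\label{lem.divide}
Suppose that $S$ has Riesz refinement and $s\le Mc$ with $M\ge1$. Then $c=\sum_{k=0}^Mc_k$ and $s=\sum_{k=0}^Mkc_k$ for some $c_k\in S$.
\end{lemma}

\begin{proof}
The case $M=1$ is clear. For $M>1$, refinement gives $s=s_1+s_2$ with $s_1\le(M-1)c$ and $s_2\le c$. By induction $c=\sum_{k<M}d_k$ and $s_1=\sum_kkd_k$. Refine again to write $d_k=d_k'+d_k''$ with $s_2=\sum_kd_k'$. Now take $c_k=d_k''+d_{k-1}'$, reading missing terms as zero.
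\end{proof}

\begin{prop}\label{prop.enough}
If $A$ admits a type semigroup, then $A$ has enough projections.
\end{prop}

\begin{proof}
By (T1), every ideal of $A\otimes\Kk$ is generated by the $p_s$ that it contains. This gives (E1), and shows that every nonzero compact ideal has the form $J=J_u$. Let $\Delta=\{\tau\in T(J):\tau(p_u)=1\}$, and let $g$ be a tolerance. We may assume that $\Delta\ne\emptyset$.

The order units of $S_u$ are directed downwards. Indeed, given two of them, Lemma~\ref{lem.divide} writes them as $\sum_kc_k$ and $\sum_kkc_k$, and $\sum_{k\ge1}c_k$ is an order unit below both. Hence
\[
\varphi(\tau)=\inf\{\hat c(\tau):c\text{ is an order unit of }S_u\}
\]
is affine and upper semicontinuous on $\Delta$. We claim that $\varphi(\tau)<g(\tau)$ at each extreme point $\tau$ of $\Delta$.

Let $I=\{y\in J:\tau(y^*y)=0\}$, and let $D$ be the image of $p_uJp_u$ in $J/I$. There is a positive $b\in J\setminus I$ with $d_\tau(b)<g(\tau)$. If $D$ is infinite-dimensional, this is because $D$ contains infinitely many orthogonal nonzero positive elements. Otherwise extremality makes $D$ a matrix algebra, so $\tau=t\Tr\circ\pi$ for some $t>0$ and some irreducible representation $\pi$ by compact operators. In that case we choose $b$ with $\pi(b)$ of rank one. Now (T1) and (T2) give $s\in S_u$ with $0<\hat s(\tau)<g(\tau)$.

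For $x\in S_u$ put $\lambda(x)=\sup\{\hat y(\tau):y\le x,\ y\in S_s\}$. Riesz refinement shows that $\lambda$ is additive. It is dominated by the state $x\mapsto\hat x(\tau)$, which is extreme by (T3), so it is a multiple of that state. Evaluation at $s$ shows that the two are equal. Hence $u=y+z$ with $y\in S_s$ and $\hat z(\tau)$ as small as we please. Since $s+z$ is an order unit of $S_u$, we get $\varphi(\tau)\le\hat s(\tau)<g(\tau)$, as claimed.

By Bauer's maximum principle, $\varphi<g$ throughout $\Delta$. Compactness and directedness then give one order unit $c$ with $\hat c<g$. This proves (E2).

The span of $\{\hat s:s\in S_u\}$ contains the constants on $\Delta$ and separates its points, by (T3). So it is uniformly dense in the continuous affine functions on $\Delta$. Given $f\in\Aff(J)$, choose $s,s'\in S_u$ and $n\ge1$ with
\[
|f-(\hat s-\hat s')/n|<g-\hat c.
\]
Write $c=\sum_kc_k$ and $s=\sum_kkc_k$, and let $t=\sum_k\lfloor k/n\rfloor c_k$. Then $0\le\hat s/n-\hat t\le\hat c$. Obtain $t'$ from $s'$ in the same way. The class $x=[p_t]-[p_{t'}]$ satisfies $|f-\hat x|<g$, which proves (E3).
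\end{proof}

\section{Full elements and comparison}\label{sec.comp}

For $x,y$ in the Cuntz semigroup $\Cu(A)$, write $x<_sy$ if $(k+1)x\le ky$ for some $k\ge1$.

\begin{defn}[\cite{OPR}]\label{def.comp}
We say that $A$ has \emph{$m$-comparison} if $x\le y_0+\dots+y_m$ whenever $x,y_i\in\Cu(A)$ and $x<_sy_i$ for all $i$.
\end{defn}

The goal of this section is the following version of the local weak comparison of \cite{KR}. Related arguments, under divisibility hypotheses that exclude elementary subquotients, appear in \cite{Win,RT}.

\begin{prop}\label{prop.comp}
Suppose that $A$ is exact, has $m$-comparison and satisfies {\rm(E1)}. Put $\gamma=4(m+1)^3$. Let $J$ be the ideal of $A\otimes\Kk$ generated by a nonzero projection $c$, and let $b\in J$ be positive and full. If $d_\tau(b)\ge\gamma\tau(c)$ for all $\tau\in T(J)$, then $c\precsim b$.
\end{prop}

We need two lemmas. The first is Tarski's alternative, with states replaced by unbounded traces.

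\begin{lemma}\label{lem.tarski}
Let $A$ be exact, let $J$ be an ideal of $A\otimes\Kk$ generated by a nonzero projection $p$, and let $a,b\in J$ be positive with $b$ full. If $d_\tau(a)<d_\tau(b)$ for all nonzero $\tau\in T(J)$, then $[(a-\eps)_+]<_s[b]$ for all $\eps>0$.
\end{lemma}

\begin{proof}
By fullness, $[(a-\eps)_+]$ and $[p]$ lie below multiples of $[b]$. By \cite[Proposition~2.1]{OPR}, it therefore suffices to show that $\nu([(a-\eps)_+])<1$ for each additive order-preserving $\nu\colon\Cu(J)\to[0,\infty]$ with $\nu([b])=1$. The regularisation $[y]\mapsto\sup_{t>0}\nu([(y-t)_+])$ equals $d_\tau$ for a lower-semicontinuous $2$-quasitrace $\tau$ \cite[Section~4]{ERS}. By exactness $\tau$ is a trace \cite{Haa}, \cite[Remark~2.29(i)]{BK}, and $\tau(p)<\infty$. If $\tau=0$, then $\nu([(a-\eps)_+])=0$. Otherwise $\nu([(a-\eps)_+])\le d_\tau(a)<d_\tau(b)\le1$.
\end{proof}

The traces in $T(J)$ cannot certify fullness, since $J$ may have traceless quotients. The second lemma makes up for this. Part~(2) is a relative of the global Glimm property; compare \cite{NTV}.

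\begin{lemma}\label{lem.full}
Suppose that $\Irr(D)$ is compact and has a basis of compact open sets.
\begin{enumerate}
\item If $D$ is unital, then its full elements are dense.
\item If every irreducible representation of $D$ has dimension at least $n$, then $D$ contains $n$ mutually orthogonal full positive elements.
\end{enumerate}
\end{lemma}

\begin{proof}
By lower semicontinuity, an element that vanishes nowhere on a compact subset of $\Irr(D)$ has norm bounded below there.

For (1), fix $y\in D$ and $\eps>0$. Choose a compact open set $U$ with
\[
\{\pi:\|\pi(y)\|\ge\eps\}\subseteq U\subseteq\{\pi:\pi(y)\ne0\}.
\]
Let $(e_k)$ be an increasing approximate unit for the ideal corresponding to $U$. For large $k$, the element $y'=ye_k^{1/2}$ is within $2\eps$ of $y$ and vanishes nowhere on $U$. It vanishes off $U$. So $y'+t1$ is full for all small $t>0$.

For (2), call a compact open set $U$ \emph{good} if there are $n$ mutually orthogonal positive elements, none of which vanishes anywhere on $U$. Given $\pi$, Kadison's transitivity theorem provides a self-adjoint $y$ such that $1,\dots,n$ are eigenvalues of $\pi(y)$. Functional calculus then shows that $\pi$ has a good neighbourhood. It remains to show that the union of good sets $U$ and $U'$ is good.

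Let $(x_i)$ and $(x_i')$ be witnesses, with norms greater than $\delta>0$ on $U$ and $U'$ respectively. Let $(e_k)$ be an increasing quasicentral approximate unit for the ideal $I$ corresponding to $U$. Replacing $x_i$ by $x_i^{1/2}e_kx_i^{1/2}$ for large $k$, we may assume that $x_i\in I$. The elements
\[
z_i=x_i+(1-e_l)x_i'(1-e_l)
\]
have norm greater than $\delta$ at every point of $U\cup U'$, and $\|z_iz_j\|\to0$ as $l\to\infty$ for $i\ne j$. Orthogonality of bounded positive elements is a stable relation \cite{Lor}. So for large $l$ there are mutually orthogonal positive elements within $\delta$ of the $z_i$, and these show that $U\cup U'$ is good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.comp}]
Put $n=m+1$. Suppose that $k\ge1$, that $x\in\Cu(J)$ is full, and that $d_\tau(x)>kn\tau(c)$ for all $\tau\ne0$. We claim that there are $y,w\in\Cu(J)$ with
\begin{equation}\label{eq.split}
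y+w\le x,\qquad kn[c]\le ny,\qquad x\le w+kn^2[c].
\end{equation}
Write $x=[a]$, and let $c'\in J$ be a projection of class $kn[c]$. Lemma~\ref{lem.tarski} and $m$-comparison give $[c']\le nx$. So $c'=\sum_{i=1}^nv_i^*v_i$ with $v_i\in a^{1/2}J$. The element $a_0=\sum_iv_iv_i^*$ satisfies
\[
[a_0]\le x,\qquad [a_0]\le n[c'],\qquad [c']\le n[a_0].
\]
As $c'$ is a projection, $[c']\le ny$ for $y=[(a_0-\eps)_+]$ and some $\eps>0$. By \cite[Lemma~7.1]{RW} there is $w$ with $y+w\le x\le[a_0]+w$. This proves the claim.

Apply \eqref{eq.split} to $x=[b]$ with $k=n$, obtaining $y$ and $w_0$. The class $y$ has rank at least $n$ in each irreducible representation of $J$. So Lemma~\ref{lem.full}(2), applied to the hereditary subalgebra generated by a representative of $y$, gives full classes $r_1,\dots,r_n$ with $\sum_ir_i\le y$.

Now apply \eqref{eq.split} successively to $x=r_i+w_{i-1}$ with $k=2$, obtaining $y_i$ and $w_i$ for $i=1,\dots,n$. This is legitimate because, for $\tau\ne0$,
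\[
d_\tau(w_{i-1})\ge\big(4n^3-n^3-2n^2(i-1)\big)\tau(c)>2n\tau(c).
\]
By induction $\sum_iy_i\le\sum_ir_i+w_0\le[b]$. Also $2n[c]\le ny_i$, so $[c]<_sy_i$. Hence $m$-comparison gives $[c]\le[b]$.
\end{proof}

\section{Lifting projections and the proofs of Theorems~\ref{thmA} and~\ref{thmB}}

The link between real rank zero and the lifting of projections goes back to Brown and Pedersen \cite{BP}. The case we need is as follows.

\begin{prop}\label{prop.lift}
Let $A$ be stable, exact and $K_0$-liftable, with $m$-comparison and enough projections. Put $\gamma=4(m+1)^3$ and $N=4\gamma+2$. Let $C$ be a unital corner of $A$, let $h\in C$ be a positive contraction, and let $B\subseteq C$ be a nonzero hereditary subalgebra such that $hB\subseteq B$ and $h-h^2\in B$. Suppose that
\begin{enumerate}
\item the ideal $J$ of $A$ generated by $B$ is compact, and $B\subseteq\Ped(J)$; and
\item some positive contraction $e\in B$ has $\Tr\pi(e)>N$ for all $\pi\in\Irr(J)$.
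\end{enumerate}
Then $h+B$ contains a projection.
\end{prop}

We keep these hypotheses for the next two lemmas. Let $1$ be the unit of $C$, and let $E=B+\CC h+\CC1$. This is a $C^*$-algebra containing $B$ as an ideal. If $\dim E/B\le1$, then $h+B$ contains $0$ or $1$. So we assume that $E/B=\CC^2$, with $h$ mapping to $(1,0)$. The \emph{rank} of a projection over $E$ means the pair of ranks of its image over $\CC^2$. Call $y\in M_l(E)$ \emph{$B$-full} if the ideal it generates contains $M_l(B)$. Until the proposition is proved, $\sim$ and $\precsim$ refer to matrices over $E$.

The function $g=\hat e/N$ is a tolerance for $J$. By (E2), fix a full projection $c\in J$ with $\hat c<g$. Since $B$ is full in $J$, we may take $c$ to be a matrix over $B$. Each $\tau\in T(J)$ is finite, hence bounded, on $B$. So it induces a bounded trace $\bar\tau$ on $E$ by $\bar\tau(y)=\lim_n\tau(u_ny)$, where $(u_n)$ is an approximate unit for $B$.

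\begin{lemma}\label{lem.relative}
\begin{enumerate}
\item Let $j\ge1$. If $y\in M_l(E)$ is positive and $B$-full, and $d_{\bar\tau}(y)\ge j\gamma\tau(c)$ for all $\tau\in T(J)$, then $jc\precsim y$.
\item If $R$ and $R'$ are projections over $E$, and the rank of $R$ is at most that of $R'$ in both coordinates, then $R\precsim R'\oplus nc$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $s$ be strictly positive in $M_l(B)$. Then $y_0=y^{1/2}sy^{1/2}$ is full in $M_l(B)$. In the GNS representation of $\bar\tau$ the support of $s$ is the identity, so $d_\tau(y_0)=d_{\bar\tau}(y)$. Proposition~\ref{prop.comp} gives $jc\precsim y_0$ over $A$, and hence over the hereditary subalgebra $B$. Finally, $y_0\precsim y$.

For (2), lift a partial isometry over $\CC^2$ to a contraction $v=R'vR$ such that $z=R-v^*v$ is a matrix over $B$. As $c$ is full, $(z-\frac12)_+=w^*w$ for some $n$ and some $w=(nc)wR$. Then $v^*v+w^*w\ge\frac12R$, so $R\precsim R'\oplus nc$.
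\end{proof}

Next we cancel $c$. Moving two summands into general position is a familiar device in nonstable $K$-theory, and Jiang \cite{Jia} proved cancellation of full projections in $\Zz$-stable algebras. That result does not apply to $E$, which has characters.

\begin{lemma}\label{lem.cancel}
Let $R$ and $R'$ be projections over $E$ with $c\precsim R$, $c\precsim R'$, and $\bar\tau(R)\ge(\gamma+1)\tau(c)$ for all $\tau\in T(J)$. If $R\oplus c\sim R'\oplus c$, then $R\sim R'$.
\end{lemma}

\begin{proof}
Let $D$ be the corner of a matrix algebra over $E$ cut down by $R\oplus c$. We may assume that $R,R'\in D$, with $1_D-R\sim c\sim1_D-R'$.

We first arrange that $RR'$ is $B$-full. Choose $q\le R$ and $q'\le R'$ equivalent to $c$, and $v\in D$ with $v^*v=q'$ and $vv^*=q$. The algebra $qDq$ is a full corner of a matrix algebra over $B$. So Lemma~\ref{lem.full}(1) gives $y\in qDq$ with $\|y\|<1$ and $qq'v^*+y$ full in $qDq$. The range projections of $(1_D+tyv)R'$, for $0\le t\le1$, form a path from $R'$ to a projection $R''$. We have
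\[
qRR''(1_D+yv)q'=q(1_D+yv)q'=(qq'v^*+y)v,
\]
so $RR''$ is $B$-full. Since $R''$ is unitarily equivalent to $R'$ in $D$, we may replace $R'$ by $R''$.

Now $Y=RR'R$ is $B$-full, and $R=Y+R(1_D-R')R\precsim Y\oplus c$. Hence $d_{\bar\tau}(Y)\ge\gamma\tau(c)$, and Lemma~\ref{lem.relative}(1) gives $c\precsim Y$. So for some $\delta>0$ the hereditary subalgebra generated by $(Y-\delta)_+$ contains a projection $c_1\sim c$. It satisfies $c_1\le R$ and $c_1R'c_1\ge\delta c_1$.

For $0\le t\le1$, the element $x_t=(R'+t(1_D-R'))c_1$ satisfies $x_t^*x_t\ge\delta c_1$. The range projections of the $x_t$ therefore form a path from a projection $c_0\le R'$ to $c_1$. Orthogonal equivalent projections are unitarily equivalent, and so are homotopic ones. Thus $1_D-R$, $c_1$, $c_0$ and $1_D-R'$ are all unitarily equivalent in $D$, and $R\sim R'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.lift}]
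We find a projection of rank $(1,0)$ over $E$, correct its traces, and then move it under $1$.

The exponential map $K_0(E/B)\to K_1(B)$ sends $(1,0)$, up to sign, to the class of $\exp(2\pi ih)$. This class vanishes in $K_1(C)$, and so in $K_1(A)$. The map $K_1(B)\to K_1(J)$ is an isomorphism \cite{Bro77}, and $K_1(J)\to K_1(A)$ is injective by hypothesis. Hence $(1,0)$ lifts to $K_0(E)$. So for some $k$ there is a projection $P_0$ over $E$ of rank $(k+1,k)$. By Lemma~\ref{lem.relative}(2), $P_0\oplus nc\sim1_k\oplus P_1$ for some $n$ and some projection $P_1\in M_l(E)$, necessarily of rank $(1,0)$.

Put $h'=(1-e)^{1/2}h(1-e)^{1/2}+e/2$. Then $h'\in h+B$, and both $h'$ and $1-h'$ dominate $e/2$. Unitaries lift from $M_l(\CC^2)$, so after conjugating $P_1$ we may assume that $P_1-(h'\oplus0)\in M_l(B)$. Since $B\subseteq\Ped(J)$, the function
\[
f(\tau)=\bar\tau(P_1)-\bar\tau(h')=\tau\big(P_1-(h'\oplus0)\big)
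\]
belongs to $\Aff(J)$. By (E3), there is $x\in K_0(J)$ with $|f+\hat x|<g$. As $c$ is full, we can write $x=[r]-i[c]$, where $i\ge0$ and $r$ is a projection over $B$ with $c\precsim r$.

Let $P=P_1\oplus r$. By Lemma~\ref{lem.relative}(2), for large $j$ there is a projection $Q$ with
\[
P\oplus Q\sim1\oplus(i+j)c\qquad\text{and}\qquad c\precsim Q.
\]
Because $\hat e/2-g=2\gamma g$, every $\tau\in T(J)$ satisfies
\begin{align*}
\bar\tau(P)-i\tau(c)&=\bar\tau(h')+(f+\hat x)(\tau)\ge2\gamma\tau(c),\\
\bar\tau(Q)-j\tau(c)&=\bar\tau(1-h')-(f+\hat x)(\tau)\ge2\gamma\tau(c).
\end{align*}

Since $c\precsim P$, the projection $P$ is $B$-full, and Lemma~\ref{lem.relative}(1) gives $2c\precsim P$. So we can remove one copy of $c$ from $P$ and leave a projection that still dominates $c$. The first inequality allows us to do this $i$ times. Thus $P\sim P'\oplus ic$ with $c\precsim P'$. Likewise $Q\sim Q'\oplus jc$, and so
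\[
P'\oplus Q'\oplus(i+j)c\sim1\oplus(i+j)c.
\]
We have $\bar\tau(1)\ge\tau(e)\ge N\tau(c)$, and hence $c\precsim1$ by Lemma~\ref{lem.relative}(1). Applying Lemma~\ref{lem.cancel} a total of $i+j$ times gives $P'\oplus Q'\sim1$. So $P'$ is equivalent to a projection in $E$. That projection has rank $(1,0)$, which says that it lies in $h+B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Lemma~\ref{lem.rr0} gives (1)$\Rightarrow$(2), and Proposition~\ref{prop.enough} gives (2)$\Rightarrow$(3). Assume (3). Real rank zero is preserved by stable isomorphism and inductive limits \cite{BP}. So we may assume that $A$ is stable, and by (E1) it suffices to treat a unital corner $C$ of $A$.

Fix a self-adjoint $a\in C$ and $\eps>0$. Put $a^+=(a-\eps)_+$ and $a^-=(-a-\eps)_+$, and define $h\in C^*(a,1)$ by
\[
a=a^+-a^-+\eps(2h-1).
\]
Then $0\le h\le1$, $ha^+=a^+$ and $ha^-=0$. The hereditary subalgebra $B_0$ of $C$ generated by $h-h^2$ annihilates $a^+$ and $a^-$. If $q\in h+B_0$ is a projection, it follows that $qa^+=a^+$ and $qa^-=0$. Then
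\[
(a^++\eps q)-(a^-+\eps(1-q))
\]
is self-adjoint, invertible and within $2\eps$ of $a$. So it is enough to find such a $q$.

We first remove the representations of small dimension. Let $N$ be as in Proposition~\ref{prop.lift}, and put $E_0=B_0+\CC h+\CC1$. Let $B_1\subseteq B_0$ be the intersection of the kernels of the irreducible representations of $B_0$ of dimension at most $N$. Then all irreducible representations of $B_1$ have dimension greater than $N$. The algebra $B_0/B_1$ has a finite composition series with homogeneous subquotients. Their spectra are Hausdorff with bases of compact open sets, so these subquotients are AF. By \cite{Bro82}, $E_0/B_1$ is AF and projections lift from its quotient $E_0/B_0$. So there is a positive contraction $h_1\in h+B_0$ with $h_1-h_1^2\in B_1$.

Next we pass to a compact ideal. The element $z=(h_1-h_1^2-\frac19)_+$ lies in $\Ped(B_1)$. The compact ideals of $B_1$ form a directed family with dense union, so one of them, say $B_2$, contains $z$. Let $J$ be the ideal of $A$ generated by $B_2$, which is compact. Let $h_2=\psi(h_1)$, where $\psi$ is $0$ on $[0,\frac13]$, is $1$ on $[\frac23,1]$, and is affine in between. Then $h_2\in h+B_0$, and $h_2-h_2^2$ is dominated by a multiple of $(z-\frac1{18})_+$. If $B_2=0$, we take $q=h_2$. Otherwise $h_2-h_2^2\in B_2\cap\Ped(J)$.

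The algebra $B_2$ has an increasing approximate unit in $\Ped(J)$, and its irreducible representations have dimension greater than $N$. By lower semicontinuity and compactness, some member $e$ of this approximate unit has $\Tr\pi(e)>N$ for all $\pi\in\Irr(J)$. Put
\[
b=e+h_2eh_2+(h_2-h_2^2)\qquad\text{and}\qquad B=\overline{bCb}.
\]
Then $B\subseteq B_2\cap\Ped(J)$, and $B$ generates $J$. The closed right ideal $\overline{bC}$ is generated by $e^{1/2}$, $h_2e^{1/2}$ and $h_2-h_2^2$. It is invariant under left multiplication by $h_2$, because $h_2^2e^{1/2}=h_2e^{1/2}-(h_2-h_2^2)e^{1/2}$. Hence $h_2B\subseteq B$. Proposition~\ref{prop.lift} now gives a projection in $h_2+B\subseteq h+B_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The algebra $A$ has $0$-comparison \cite{Ror04}. Every nonzero unital corner of $A\otimes\Kk$ is $\Zz$-stable \cite{TW}, so it contains $\Zz$ unitally and has no finite-dimensional representations. Thus every $g>0$ is a tolerance, and (E3) is equivalent to condition~(3). By Theorem~\ref{thmA}, it remains to deduce (E2) from (3).

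Given $J$ and $g>0$, choose projections $p,q\in J$ with $p$ full and $0<\hat p-\hat q<g$. A unital copy of $\Zz$ in $pJp$ contains a positive element $z$ of norm one with $d_\tau(z)<\tau(p)-\tau(q)$ for all $\tau\ne0$. Lemma~\ref{lem.tarski} gives $((q\oplus z)-\frac14)_+\precsim p$. So $((q\oplus z)-\frac12)_+=v^*v$ with $vv^*\in pJp$. Hence $pJp$ contains a projection $q'\sim q$ that is orthogonal to an element equivalent to $(z-\frac12)_+$. The latter is full because $\Zz$ is simple. So $c=p-q'$ is full, and $\hat c<g$.
\end{proof}

\begin{remark}
Exactness entered the proofs only to ensure that quasitraces are traces. The comparison hypothesis was used only for (3)$\Rightarrow$(1) of Theorem~\ref{thmA}.
\end{remark}

\section{Ample groupoids and the proofs of Theorems~\ref{thmC} and~\ref{thmD}}

Groupoids here are second-countable, locally compact and Hausdorff. Such a groupoid $G$ is \emph{ample} if it is \'etale with a basis of compact open bisections, and \emph{principal} if its isotropy is trivial. It has \emph{dynamic asymptotic dimension at most $d$} if, for each open relatively compact $K\subseteq G$, the set $r(K)\cup s(K)$ is covered by open sets $U_0,\dots,U_d$ such that each $K\cap G|_{U_i}$ generates a relatively compact subgroupoid.

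Let $H$ be the product of $G$ with the full equivalence relation on $\NN$, so that $C^*_r(H)=C^*_r(G)\otimes\Kk$. Call two compact open subsets of $H^{(0)}$ equivalent if they are the source and range of a compact open bisection. Under disjoint union the classes form a monoid $S(G)$, the groupoid analogue \cite{BL,RS} of the semigroups in \cite{PSS,Rai}. Intersecting two partitions of a compact open set shows that it has Riesz refinement. It maps to $V(C^*_r(G))$ by $[W]\mapsto[1_W]$.

\begin{prop}\label{prop.groupoid}
If $G$ is ample, principal and amenable, then $S(G)$ is a type semigroup for $C^*_r(G)$.
\end{prop}

\begin{proof}
Let $\Phi\colon C^*_r(H)\to C_0(H^{(0)})$ be the canonical expectation. For $a\in C_c(H)$, the support of $a-\Phi(a)$ is compact and contains no element with equal range and source. So every unit has a neighbourhood whose compact open subsets $W$ satisfy
\begin{equation}\label{eq.pinch}
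1_Wa1_W=1_W\Phi(a).
\end{equation}
By \cite[Section~II.4]{Ren}, every ideal has the form $I=\{a:\Phi(a^*a)|_Y=0\}$ for a closed invariant set $Y$, and the quotient is $C^*_r(H|_Y)$.

If $b\notin I$ is positive, then $t=\Phi(b)(x)>0$ for some $x\in Y$. Approximating $b$ from $C_c(H)$ and using \eqref{eq.pinch}, we find a compact open $W\ni x$ with $\|1_Wb1_W-t1_W\|<t$. So $1_W\precsim b$ and $1_W\notin I$. This is (T1).

If $1_W$ lies in the ideal generated by $1_U$, then $W$ lies in the saturation of $U$. Compactness gives $[W]\le n[U]$ for some $n$. This is (T2).

For (T3), let $u=[U]$. A state on $S(G)_u$ gives a finitely additive invariant probability measure on the clopen subsets of $U$, and hence an invariant Borel probability measure $\mu$ on $U$. Then $a\mapsto\int\Phi(a)\,d\mu$ is a tracial state on $C^*_r(H|_U)$. It induces the given state on all $s\le u$, and these generate $S(G)_u$ by refinement. Summing \eqref{eq.pinch} over a fine clopen partition of $U$ shows that every tracial state on $C^*_r(H|_U)$ factors through $\Phi$. This gives uniqueness.
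\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By \cite[Theorem~8.6]{GWY}, $C^*_r(G)$ has finite nuclear dimension. In particular it is nuclear, so $G$ is amenable \cite[Theorem~5.6.18]{BO}, and the quotients of $C^*_r(G)$ are the algebras $C^*_r(G|_Y)$. The first statement follows from Theorem~\ref{thmA} and Proposition~\ref{prop.groupoid}.

For the second, we use the following results of B\"onicke, Dell'Aiera, Gabe and Willett \cite{BDGW}. If $L$ is a principal ample groupoid of dynamic asymptotic dimension at most $d$, then its homology groups $H_n(L)$ vanish for $n>d$. If $d\le2$, there is moreover an exact sequence
\[
0\to H_0(L)\to K_0(C^*_r(L))\to H_2(L)\to0,
\]
in which $H_0(L)\to K_0(C^*_r(L))$ is induced by $C_0(L^{(0)})\subseteq C^*_r(L)$.

If $G$ has dynamic asymptotic dimension at most one, then so does each $G|_Y$. Hence $K_0(C^*_r(G|_Y))$ is generated by classes of compact open subsets of $Y$. Each such set is the intersection of $Y$ with a compact open subset of $G^{(0)}$, so its class lifts.
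\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Both crossed products have finite nuclear dimension by Szab\'o's theorem \cite{Sza}. By Theorem~\ref{thmA} and Proposition~\ref{prop.groupoid}, we need only decide whether restriction to each closed invariant set $Y$ is surjective on $K_0$. Note that $C(\Omega,\ZZ)\to C(Y,\ZZ)$ is surjective and that $K_1(C(Y))=0$.

For (1), the Pimsner--Voiculescu sequence identifies $K_0(C(Y)\rtimes\ZZ)$ with the coinvariants of $C(Y,\ZZ)$. So restriction is surjective.

For (2), two applications of the same sequence give a natural exact sequence
\[
0\to C(Y,\ZZ)_{\ZZ^2}\to K_0(C(Y)\rtimes\ZZ^2)\to C(Y,\ZZ)^{\ZZ^2}\to0,
\]
with coinvariants on the left and invariants on the right. So restriction is surjective exactly when every invariant function in $C(Y,\ZZ)$ extends to an invariant function in $C(\Omega,\ZZ)$. It suffices to test this on $1_{Y_1}$, where $Y=Y_1\sqcup Y_2$ with both parts closed and invariant. If $f$ is such an extension of $1_{Y_1}$, then $f^{-1}(1)$ is a clopen invariant set containing $Y_1$ and missing $Y_2$. Conversely, the indicator function of such a set is an extension.
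\end{proof}

\begin{example}
Let $\Omega$ be the product of the full shift $\{0,1\}^{\ZZ^d}$ with a free $\ZZ^d$-odometer. The action is free and topologically transitive, so its only clopen invariant sets are $\emptyset$ and $\Omega$. The two constant configurations give disjoint closed invariant sets. So the crossed product has real rank zero for $d=1$, but not for $d=2$.
\end{example}

\section{Uniform Roe algebras and the proof of Theorem~\ref{thmE}}\label{sec.roe}

A metric space $X$ has \emph{bounded geometry} if, for each $n$, its balls of radius $n$ have uniformly bounded cardinality. Then $C^*_u(X)$ is the closure of the operators of finite propagation on $\ell^2(X)$. An \emph{$n$-component} of a subset of $X$ is a maximal subset connected by steps of length at most $n$. The space has \emph{asymptotic dimension at most one} if, for each $n$, there is a partition $X=X_{n,0}\sqcup X_{n,1}$ whose two parts have $n$-components of uniformly bounded diameter.

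To apply Theorem~\ref{thmC}, we approximate the coarse groupoid by second-countable ones, following Skandalis, Tu and Yu \cite{STY}.

\begin{lemma}\label{lem.roe}
Let $X$ have bounded geometry and asymptotic dimension at most one. Then $C^*_u(X)$ is the closure of a directed union of algebras $C^*_r(G)$, where each $G$ is second-countable, principal, ample and Hausdorff, with dynamic asymptotic dimension at most one.
\end{lemma}

\begin{proof}
For each $n$, the graph joining distinct points at distance at most $n$ has bounded degree. So its edges split into finitely many matchings, each of which defines an involution of $X$. Let $\Gamma$ be the countable group generated by all these involutions. It acts transitively, each element has bounded displacement, and $C^*_u(X)$ is generated by $\ell^\infty(X)$ and the permutation unitaries $u_t$, $t\in\Gamma$.

For each $t\in\Gamma$, partition $X$ into the fixed set of $t$ and three sets $W$ with $tW\cap W=\emptyset$. Let $\mathcal B$ be any countable $\Gamma$-invariant Boolean algebra of subsets of $X$ containing all these sets, all singletons, and all $X_{n,i}$. Its Stone space $\Omega$ is compact, metrisable and zero-dimensional, and contains $X$ as a dense orbit. By construction, each $t\in\Gamma$ has a clopen fixed set in $\Omega$. So the groupoid $G$ of germs of the action is second-countable, ample and principal. It is Hausdorff because $(r,s)\colon G\to\Omega\times\Omega$ is continuous and injective.

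The regular representation of $C^*_r(G)$ on $\ell^2(X)$ is faithful, since $X$ is dense and the expectation onto $C(\Omega)$ is faithful. Its image is generated by the $u_t$ and the $1_W$ with $W\in\mathcal B$. As $\mathcal B$ varies, these images form a directed family with dense union in $C^*_u(X)$.

It remains to bound the dimension of $G$. A relatively compact set $K\subseteq G$ consists of germs of elements of a finite symmetric set $F\subseteq\Gamma$. Let $n$ bound their displacements, and let $M$ bound the cardinalities of the $n$-components of $X_{n,0}$ and $X_{n,1}$. Let $U_0,U_1$ be the corresponding clopen partition of $\Omega$.

Suppose that $M+1$ distinct points of $U_i$ could be reached from some $\omega\in U_i$ by $F$-paths inside $U_i$. The same words in $F$ would do this for all points near $\omega$, including a point of $X$. This contradicts the choice of $M$. As $G$ is principal, every element of the subgroupoid generated by $K\cap G|_{U_i}$ is therefore the germ of a word of length at most $M$ in $F$. These germs form a compact set.
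\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmE}]
The algebras in Lemma~\ref{lem.roe} have real rank zero by Theorem~\ref{thmC}, and this passes to the closure of a directed union \cite{BP}. A finitely generated virtually free group $\Gamma$ is quasi-isometric to a tree, so it has asymptotic dimension at most one, and $C^*_u(\Gamma)\cong\ell^\infty(\Gamma)\rtimes_r\Gamma$.
\end{proof}

\begin{remark}
The case $X=\ZZ$ does not need \cite{BDGW}. Indeed, $\ell^\infty(\ZZ)$ is the closure of the directed union of its separable translation-invariant subalgebras that are generated by projections and contain the periodic functions. Theorem~\ref{thmD}(1) applies to each of these.
\end{remark}

\begin{remark}
Together with \cite{LW}, Theorem~\ref{thmE} shows that $C^*_u(\ZZ^d)$ has real rank zero if and only if $d\le1$. We do not know whether the converse of Theorem~\ref{thmE} holds for arbitrary spaces of bounded geometry.
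\end{remark}

\begin{thebibliography}{99}
\bibitem{AP} P.~Ara and E.~Pardo, \emph{Refinement monoids with weak comparability and applications to regular rings and $C^*$-algebras}, Proc. Amer. Math. Soc. 124 (1996).
\bibitem{BNS} S.~Bezuglyi, Z.~Niu and W.~Sun, \emph{$C^*$-algebras of a Cantor system with finitely many minimal subsets: structures, $K$-theories, and the index map}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem{BR} B.~Blackadar and M.~R{\o}rdam, \emph{Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras}, J. Algebra 152 (1992).
\bibitem{BK} E.~Blanchard and E.~Kirchberg, \emph{Non-simple purely infinite $C^*$-algebras: the Hausdorff case}, J. Funct. Anal. 207 (2004).
\bibitem{BDGW} C.~B\"onicke, C.~Dell'Aiera, J.~Gabe and R.~Willett, \emph{Dynamic asymptotic dimension and Matui's HK conjecture}, Proc. Lond. Math. Soc. 126 (2023).
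\bibitem{BL} C.~B\"onicke and K.~Li, \emph{Ideal structure and pure infiniteness of ample groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems 40 (2020).
\bibitem{Bro77} L.~G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. 71 (1977).
\bibitem{Bro82} L.~G. Brown, \emph{Extensions of AF algebras: the projection lifting problem}, Proc. Sympos. Pure Math. 38, Part 1 (1982).
\bibitem{BP} L.~G. Brown and G.~K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. 99 (1991).
\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem{CEI} K.~T. Coward, G.~A. Elliott and C.~Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. 623 (2008).
\bibitem{Dix} J.~Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.
\bibitem{ERS} G.~A. Elliott, L.~Robert and L.~Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011).
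\bibitem{GWY} E.~Guentner, R.~Willett and G.~Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. 367 (2017).
\bibitem{Haa} U.~Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).
\bibitem{Jia} X.~Jiang, \emph{Nonstable $K$-theory for $\Zz$-stable $C^*$-algebras}, preprint, 1997.
\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).
\bibitem{LW} K.~Li and R.~Willett, \emph{Low-dimensional properties of uniform Roe algebras}, J. Lond. Math. Soc. 97 (2018).
\bibitem{Lor} T.~A. Loring, \emph{Lifting solutions to perturbing problems in $C^*$-algebras}, Amer. Math. Soc., 1997.
\bibitem{NTV} P.~W. Ng, H.~Thiel and E.~Vilalta, \emph{The Global Glimm Property for $C^*$-algebras of topological dimension zero}, preprint, 2025.
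\bibitem{PSS} D.~Pask, A.~Sierakowski and A.~Sims, \emph{Unbounded quasitraces, stable finiteness and pure infiniteness}, arXiv preprint, May 2017.
\bibitem{PR} C.~Pasnicu and M.~R{\o}rdam, \emph{Purely infinite $C^*$-algebras of real rank zero}, J. Reine Angew. Math. 613 (2007).
\bibitem{Ped} G.~K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.
\bibitem{Phi} N.~C. Phillips, \emph{Crossed products of the Cantor set by free minimal actions of $\ZZ^d$}, Comm. Math. Phys. 256 (2005).
\bibitem{Put} I.~F. Putnam, \emph{On the topological stable rank of certain transformation group $C^*$-algebras}, Ergodic Theory Dynam. Systems 10 (1990).
\bibitem{Rai} T.~Rainone, \emph{Finiteness and paradoxical decompositions in $C^*$-dynamical systems}, J. Noncommut. Geom. 11 (2017).
\bibitem{RS} T.~Rainone and A.~Sims, \emph{A dichotomy for groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems 40 (2020).
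\bibitem{Ren} J.~Renault, \emph{A groupoid approach to $C^*$-algebras}, Lecture Notes in Math. 793, Springer, 1980.
\bibitem{Rob} L.~Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. 4 (2011).
\bibitem{RT} L.~Robert and A.~Tikuisis, \emph{Nuclear dimension and $\Zz$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{Ror04} M.~R{\o}rdam, \emph{The stable and the real rank of $\Zz$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).
\bibitem{RW} M.~R{\o}rdam and W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010).
\bibitem{STY} G.~Skandalis, J.-L. Tu and G.~Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002).
\bibitem{Sza} G.~Szab\'o, \emph{The Rokhlin dimension of topological $\ZZ^m$-actions}, Proc. Lond. Math. Soc. 110 (2015).
\bibitem{TW} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).
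\bibitem{Weh} F.~Wehrung, \emph{Injective positively ordered monoids I}, J. Pure Appl. Algebra 83 (1992).
\bibitem{Win} W.~Winter, \emph{Nuclear dimension and $\Zz$-stability of pure $C^*$-algebras}, Invent. Math. 187 (2012).
\end{thebibliography}

\end{document}
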